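\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\dlog}{d\!\log}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
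\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dv}{div}

\title{Poisson toric degenerations come from cluster structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cluster structures give rise to toric degenerations. We prove a converse. Let $X$ be a factorial affine Poisson variety with an action of a torus $T$. Suppose that a valuation degenerates $X$, together with its bracket, to a toric variety whose dense orbit is a single $T$-orbit of symplectic leaves. Then the coordinate ring of $X$ is an upper cluster algebra, compatibly with the bracket. The valuation takes lowest terms in a cluster, and the total space of the degeneration is given by the same cluster algebra with coefficients. In particular $X$ is rational. No candidate seed is needed: the cluster variables are produced by the minimal model program.
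\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
Inserting coefficients into the mutation formulas turns a cluster variety into a family, and letting the coefficients vanish turns it into a torus. Gross, Hacking, Keel and Kontsevich used this to degenerate compactified $\mathcal A$-varieties to toric varieties \cite{GHKK}. Bossinger, Fr\'ias-Medina, Magee and N\'ajera Ch\'avez set up a general theory of cluster varieties with coefficients and obtained the dual degenerations of $\mathcal X$-varieties \cite{BFMN}. Other toric degenerations, first built by different means, have since been recognized as instances of this construction. The Rietsch--Williams degeneration \cite{RW}, examined in \cite[\S7.1]{BFMN}, is one of them.

In all of this work the cluster structure is given in advance. Yet finding it is usually the hard part. One has to guess a seed, and the guess depends on combinatorics special to the variety at hand. In this paper we reverse the implication:
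\begin{center}
\emph{a toric degeneration that respects a sufficiently nondegenerate\\ Poisson bracket forces a cluster structure to exist.}
\end{center}
This gives a general existence theorem for cluster structures. It also shows that, for factorial varieties, every degeneration of this kind is obtained by inserting coefficients.

\subsection{Toric degenerations}
We work over $\C$ and describe toric degenerations by valuations, as in \cite{And,KaMa}. Let $A$ be a finitely generated Poisson domain of dimension $n\geq1$, with fraction field $K$. Let a torus $T$, possibly trivial, act on $A$ by Poisson automorphisms. Its Lie algebra $\ft$ acts on $K$ by derivations. All valuations are trivial on $\C$. We call a valuation $w$ of $K$ \emph{logarithmic} if
\begin{equation}\label{eq:log}
w(\{f,g\})\geq w(f)+w(g)\quad\text{and}\quad w(tf)\geq w(f)
\qquad (f,g\in K,\ t\in\ft).
\end{equation}
By the Leibniz rule it suffices to check this on $A$.

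\begin{definition}\label{def:main}
Let $M\cong\Z^n$ be a totally ordered lattice. A \emph{Poisson toric degeneration} of $A$ is a surjective logarithmic valuation $\nu\colon K^\times\to M$ such that
\begin{enumerate}
\item the monoid $S=\nu(A\setminus0)$ is finitely generated and saturated;
\item for each $m\in S$ the space $\{f\in A:\nu(f)\geq m\}$ is finite dimensional.
\end{enumerate}
\end{definition}

The associated graded ring is $\C[S]$. It inherits a bracket and an action of $\ft$ of the form
\[
\{z^m,z^{m'}\}=\lambda(m,m')z^{m+m'},\qquad t z^m=\bar t(m)z^m,
\]
where $\lambda$ is a complex skew form and $\bar t$ is linear (see \S\ref{sec:val}). We say that $\nu$ is \emph{nondegenerate} if
\begin{equation}\label{eq:nondeg}
\{m\in M_\C:\ \lambda(\,\cdot\,,m)=0\text{ and }\bar t(m)=0\text{ for all }t\in\ft\}=0 .
\end{equation}
In other words, the dense torus of $\Spec\C[S]$ is a single $T$-orbit of symplectic leaves.

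The model case is a positively graded upper cluster algebra of full rank for which the full Fock--Goncharov conjecture holds, with a compatible bracket and its full grading torus. Its $\mathbf g$-vector valuations are nondegenerate Poisson toric degenerations \cite{GHKK,CMMM}. Our main result goes the other way.

\begin{theorem}\label{main}
Suppose that $A$ is factorial and has a nondegenerate Poisson toric degeneration $\nu$. Then there is a skew-symmetrizable seed $(x_1,\dots,x_n;\widetilde B)$ of full rank in $K$ with the following properties.
\begin{enumerate}
\item $A$ is the upper cluster algebra of this seed, with the frozen variables not inverted.
\item Every cluster is log-canonical and consists of $T$-eigenvectors. The frozen variables are the prime factors of the $T$-Pfaffian \eqref{eq:pf} of the bracket.
\item The $\nu(x_i)$ form a basis of $M$, and $\nu$ sends a Laurent polynomial in the $x_i$ to its lowest exponent.
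\item For $e\in\Hom(M,\Z)$ close to the order (see \S\ref{sec:rees}), the Rees algebra which degenerates $A$ to $\C[S]$ over $\C[\tau]$ is the upper cluster algebra of the same seed with additional coefficients $\tau^{\pair{b_k}{e}}$. Here the $b_k\in M$ are the columns of $\widetilde B$.
\end{enumerate}
\end{theorem}

In particular $\Spec A$ contains an open torus, and $K$ is a rational function field with a log-canonical bracket. So these algebras satisfy the quadratic Poisson Gelfand--Kirillov property of \cite{GL}. The theorem applies to projective varieties through their Cox rings.

The closest earlier result is due to Goodearl and Yakimov \cite{GY}. They construct cluster structures on symmetric Poisson CGL extensions, which are polynomial rings with a triangular bracket, and they also prove that the cluster algebra equals the upper one. Lu and Matviichuk \cite{LuMa} obtain such extensions by deforming log-canonical brackets on affine space. Theorem~\ref{main} assumes no presentation of $A$, no triangularity, and no rationality of $\Spec A$ or of $\lambda$. The link between cluster algebras and log-canonical brackets goes back to \cite{GSV03}. For relations between toric specializations and torus charts in Fano mirror symmetry see \cite{Cor}, and for the birational geometry of pairs with a torus chart see \cite{EFM}.

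\subsection{The geometric setting}
Gross, Hacking and Keel explained that a cluster variety is essentially a log Calabi--Yau variety with a nondegenerate two-form and a toric model \cite{GHK,HK}. The last step of our proof, in \S\ref{sec:seed}, is a version of their observation. The real problem is to find the toric model, since a torus in the special fiber of a family need not give one in the general fiber.

The bracket provides a volume form, and the degeneration shows that the complement $U$ of its poles is log Calabi--Yau. We shrink $U$ to a torus by alternating two moves.
\begin{itemize}
\item Starting from a regular function, the minimal model program produces another one which vanishes at least as much at infinity and whose divisor can be contracted. We invert it.
\item The Hamiltonian vector field of the logarithm of a unit is locally finite. So each new unit gives a new grading.
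\end{itemize}
The danger is that the first move only returns a unit we already had. We prevent this by twisting the valuation with the gradings from the second move.

\subsection{An example}
Let $A=\C[x,y,z]$, let $T=\C^*$ act by scaling, and take the Jacobian bracket of $p=xyz-x^3-y^3$:
\[
\{x,y\}=xy,\qquad \{y,z\}=yz-3x^2,\qquad \{z,x\}=zx-3y^2 .
\]
For a monomial order refining the weights $(1,1,2)$ the leading terms are log-canonical. The kernel of $\lambda$ is spanned by the exponent of $xyz$, which has nonzero $T$-weight. So the theorem applies. The $T$-Pfaffian is a multiple of $p$, and a seed is $(x,y,p)$ with $p$ frozen and
\[
x\,(yz-x^2)=p+y^3,\qquad y\,(xz-y^2)=p+x^3 .
\]
This is the Kronecker quiver with three arrows. The degeneration with weights $(1,1,2)$ replaces the right hand sides by $p+\tau y^3$ and $p+\tau x^3$. The only cluster variables of $T$-weight one are $x$ and $y$, so $z=(p+x^3+y^3)/xy$ is not a polynomial in cluster and frozen variables. Thus the word ``upper'' cannot be removed from Theorem~\ref{main}.

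\begin{remark}
Some nondegeneracy is needed. The bracket $\{x,y\}=1$ on $\C[x,y]$ degenerates to $\lambda=0$. It has no rational log-canonical coordinates, since $dx\wedge dy$ has a triple pole at infinity. We do not treat non-factorial rings. We also do not prove that the seed can be chosen so that $\nu$ is its $\mathbf g$-vector valuation, that is, so that all $b_k$ are positive in $M$.
\end{remark}

\subsection{Structure of the paper}
In \S\ref{sec:deg} we pass from $\nu$ to one-parameter families and construct the volume form. In \S\ref{sec:models} we build compactifications and carry out the first move. In \S\ref{sec:cluster} we carry out the second move and prove Theorem~\ref{main}. In \S\ref{sec:ex} we show how the hypotheses are checked in practice, for polynomial rings and for Belavin--Drinfeld brackets on simple groups.

\section{Poisson toric degenerations}\label{sec:deg}

\subsection{Reminders on cluster algebras}\label{sec:rem}
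A \emph{seed} consists of free generators $x_1,\dots,x_n$ of $K$, a set of mutable indices, and an integer matrix $\widetilde B=(b_{jk})$ with a column $b_k\in\Z^n$ for each mutable $k$. The square submatrix on the mutable indices must be skew-symmetrizable. The seed has \emph{full rank} if the $b_k$ are linearly independent. Mutation at $k$ replaces $x_k$ by
\[
x_k'=\big(x^{[b_k]_+}+x^{[-b_k]_+}\big)/x_k .
\]
Let $T_0$ be the torus of the seed and $T_k$ the torus of its mutation at $k$. Let $\mathcal U$ be the intersection of the Laurent rings of all seeds obtained by iterated mutation. In full rank, by \cite[Corollary~1.9]{BFZ},
\begin{equation}\label{eq:bound}
\mathcal U=\mathcal O(T_0)\cap\bigcap_k\mathcal O(T_k).
\end{equation}
The order of a Laurent expansion in a frozen variable does not depend on the seed, because no exchange binomial is divisible by that variable. The \emph{upper cluster algebra with frozen variables not inverted} is the subring of $\mathcal U$ on which all these orders are nonnegative.

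Suppose that $\{x_i,x_j\}=\lambda_{ij}x_ix_j$ and that $\sum_j\lambda_{ij}b_{jk}=0$ for all $i\neq k$. These conditions are preserved by mutation, so every cluster is then log-canonical \cite{GSV03}.

We will often use the following elementary fact. Let $w$ be a divisorial valuation of $K$, with $w(g_1)=1$ and $w(g_2)=\dots=w(g_n)=0$. Then
\begin{equation}\label{eq:res}
\ord_w(\dlog g_1\wedge\dots\wedge\dlog g_n)\geq-1,
\end{equation}
with equality if and only if the residues of $g_2,\dots,g_n$ are algebraically independent.

\subsection{The limit bracket}\label{sec:val}
From now until the end of \S\ref{sec:cluster}, $A$ and $\nu$ are as in Theorem~\ref{main}. Put $X=\Spec A$ and $N=\Hom(M,\Z)$.

By Abhyankar's inequality the residue field of $\nu$ is $\C$. So if $\nu(f)=\nu(g)$, then $\nu(f-cg)>\nu(f)$ for some $c\in\C^*$. The subring $\{f\in A:\nu(f)\geq0\}$ is a finite dimensional domain, hence equals $\C$. Thus the nonzero elements of $S$ are negative, and $A^\times=\C^*$.

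Call a derivation $\xi$ of $K$ \emph{bounded} if $\nu(\xi f)\geq\nu(f)$ for all $f$. The residue of $\xi f/f$ is then additive under products. It vanishes when $\nu(f)=0$, since such an $f$ is a constant plus an element of positive value. Hence there is $\bar\xi\in N_\C$ with
\begin{equation}\label{eq:symbol}
\nu\big(\xi f-\bar\xi(\nu(f))f\big)>\nu(f)\qquad(f\in K^\times).
\end{equation}
This applies to $t\in\ft$ and to the Poisson derivations
\[
\xi_u=u^{-1}\{u,\,\cdot\,\}\qquad(u\in K^\times).
\]
By skew-symmetry $\bar\xi_u=\lambda(\nu(u),\,\cdot\,)$ for a skew form $\lambda$ on $M$. Condition \eqref{eq:nondeg} says that the $\bar\xi_u$ and the $\bar t$ span $N_\C$.

\subsection{One-parameter families}\label{sec:rees}
Given finitely many positive elements of $M$, the functionals positive on all of them form a nonempty open cone in $N_\R$. We say that a statement holds for $e$ \emph{close to the order} if it holds for all primitive $e\in N$ in some cone of this form. The next lemma is the usual passage from a valuation to a weight filtration \cite{Cal,And,KaMa}, keeping track of the bracket.

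\begin{lemma}\label{lem:e}
There is a basis $(a_m)_{m\in S}$ of $A$ with $\nu(a_m)=m$ such that, for $e$ close to the order,
\[
\val_e\Big(\sum c_ma_m\Big)=\min\{\pair me:c_m\neq0\}
\]
defines a logarithmic valuation of $K$. It is negative on $A\setminus\C$, and the associated graded ring of $A$ is $\C[S]$. For any given $f\in K^\times$ and $e$ close to the order, $\val_e(f)=\pair{\nu(f)}e$ and the initial form of $f$ is a multiple of $z^{\nu(f)}$.
\end{lemma}

\begin{proof}
Choose $g_1,\dots,g_s\in A$ whose values generate $S$, and let $a_m$ be a monomial in the $g_i$ of value $m$. Only finitely many elements of $S$ exceed a given one. So repeated subtraction of leading terms ends, and the $a_m$ form a basis.

The relations of $S$ are generated by finitely many equalities $\nu(g^\alpha)=\nu(g^\beta)$. For each of them, some $g^\alpha-cg^\beta$ with $c\neq0$ is a combination of $a_m$ with $m-\nu(g^\alpha)>0$. Likewise $\{g_i,g_j\}$ is a combination of $a_m$ with $m-\nu(g_ig_j)\geq0$, and $tg_i$ is a combination of $a_m$ with $m-\nu(g_i)\geq0$. Let $P$ be the monoid generated by the finitely many differences that occur.

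By descending induction on $m$, any monomial in the $g_i$ of value $m$ is a nonzero multiple of $a_m$ plus a combination of $a_{m+d}$ with $d\in P\setminus0$. This applies to $a_ma_{m'}$. It also shows that $\{a_m,a_{m'}\}$ only involves indices in $m+m'+P$, and that $ta_m$ only involves indices in $m+P$.

Take $e$ positive on $P\setminus0$ and negative on $S\setminus0$. Then $\val_e$ defines a multiplicative filtration with the same associated graded ring as $\nu$, namely the domain $\C[S]$. So it is a valuation, and it satisfies \eqref{eq:log}. The last assertion imposes finitely many more inequalities on $e$, coming from the expansions of a numerator and a denominator of $f$.
\end{proof}

The \emph{Rees algebra} is
\[
R_e=\bigoplus_{d\geq0}\{f\in A:\val_e(f)\geq-d\}\,\tau^d .
\]
It is finitely generated, its degree zero part is $\C$, and
\[
R_e/(\tau)=\C[S],\qquad R_e[\tau^{-1}]=A[\tau^{\pm1}].
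\]
Since $\tau$ is prime, $R_e$ is factorial by Nagata's criterion. For $f\in K^\times$ we write $\tilde f=f\tau^{-\val_e(f)}$.

\subsection{The volume form}
Let $\pi$ be the Poisson bivector and let $2r$ be the rank of $\lambda$. By \eqref{eq:nondeg} we can choose $t_1,\dots,t_{n-2r}\in\ft$ with $\lambda^r\wedge\bar t_1\wedge\dots\wedge\bar t_{n-2r}\neq0$. Following \cite{LuMo}, we call
\begin{equation}\label{eq:pf}
\sigma=\pi^r\wedge t_1\wedge\dots\wedge t_{n-2r}
\end{equation}
the \emph{$T$-Pfaffian}. Fix $z_1,\dots,z_n\in K$ whose values form a basis of $M$. The function $u_0=\sigma(\dlog z_1,\dots,\dlog z_n)$ has value zero, so $\sigma\neq0$. Let
\[
\Omega=\sigma^{-1}=u_0^{-1}\,\dlog z_1\wedge\dots\wedge\dlog z_n .
\]
Since $\sigma$ is regular on the smooth locus of $X$ and $A$ is factorial, the divisor of $\Omega$ on $X$ is $-\dv(p)$ for some $p\in A$.

\begin{lemma}\label{lem:tangent}
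The valuations given by the prime factors of $p$ are logarithmic.
\end{lemma}

\begin{proof}
We first show that $\pi^{r+1}=0$. Choose $n$ derivations among the $\xi_{z_i}$ and the elements of $\ft$ whose images in $N_\C$ form a basis. Their matrix with respect to the derivations $\partial_j=z_j\partial/\partial z_j$ is invertible over the valuation ring of $\nu$. So the $\partial_j$ are bounded.

Suppose $\pi^{r+1}\neq0$. Among its coefficients $\eta_I=\pi^{r+1}(\dlog z_i:i\in I)$ pick one of least value $m$. Since $\lambda^{r+1}=0$, we have $m>0$. If $\xi$ is one of the $\xi_{z_j}$ or lies in $\ft$, then it preserves $\pi$, and so
\[
\xi(\eta_I)=\sum_{i\in I}\pi^{r+1}\big(\dots,d(\xi z_i/z_i),\dots\big).
\]
Each $\xi z_i/z_i$ is a constant plus an element of positive value. As the $\partial_j$ are bounded, the right hand side has value greater than $m$. Thus $\bar\xi(m)=0$ for all these $\xi$, contradicting \eqref{eq:nondeg}.

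Contracting $\pi^{r+1}=0$ with $dg$ gives $\pi^r\wedge H_g=0$, where $H_g=\{g,\cdot\}$. Since $[t,H_f]=H_{tf}$, every $H_f$ preserves $\sigma$. So does every $t\in\ft$. A regular vector field preserving $\sigma$ is tangent to each component of its zero divisor. Hence each prime factor $p'$ of $p$ divides $\{p',f\}$ and $tp'$ for all $f\in A$ and $t\in\ft$. This gives \eqref{eq:log}.
\end{proof}

We use inversion of adjunction in the following form. Let $V$ be a normal variety with $K_V$ Cartier, let $V_0$ be a normal Cartier prime divisor, and let $D$ be an effective Cartier divisor not containing $V_0$. If $(V_0,D|_{V_0})$ is log canonical, then so is $(V,V_0+D)$ near $V_0$ \cite{Kaw}. If $V_0$ is klt, then $(V,V_0)$ is plt near $V_0$ \cite[Theorem~5.50]{KM}.

\begin{proposition}\label{prop:lc}
\begin{enumerate}
\item $X$ is klt, and $\ord_w\Omega\geq-1$ for every divisorial valuation $w$ of $K$.
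\item For $e$ close to the order, $\val_e$ is divisorial and $\Omega$ has a simple pole along it.
\item $M=S-\Z_{\geq0}\,\nu(p)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $e$ so that the last assertion of Lemma~\ref{lem:e} holds for $p$, $u_0$ and the $z_i$. After a monomial change of the $z_i$ we have $\val_e(z_1)=1$ and $\val_e(z_i)=0$ for $i>1$. The residues of $z_2,\dots,z_n$ are independent monomials. So (2) follows from \eqref{eq:res}.

Let $V=\Spec R_e$, $V_0=\dv(\tau)=\Spec\C[S]$ and $D=\dv(\tilde p)$. The form
\[
\Omega\wedge\dlog\tau=u_0^{-1}\,\dlog\tilde z_1\wedge\dots\wedge\dlog\tilde z_n\wedge\dlog\tau
\]
has divisor $-V_0-D$. Its residue along $V_0$ is a nonzero multiple of the invariant volume form of the torus. Since $V$ is smooth along the smooth locus of the normal variety $V_0$, adjunction shows that $D|_{V_0}=\dv(z^{\nu(p)})$ is the reduced toric boundary. Thus $\nu(p)$ is interior to the cone spanned by $S$, which proves (3).

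It also follows that $(V_0,D|_{V_0})$ is log canonical, and that $V_0$ is a Gorenstein toric variety, hence klt. So near $V_0$ the pair $(V,V_0+D)$ is log canonical and $(V,V_0)$ is plt. The loci where these properties fail are closed and invariant under the grading. If nonempty they would contain the vertex of $V$, which lies in $V_0$. So they are empty, and in particular $X$ is klt.

Finally let $w$ be a divisorial valuation of $K$. Extend it to $K(\tau)$ by $\sum f_j\tau^j\mapsto\min(w(f_j)+jd)$. For $d\gg0$ this divisorial valuation has a center on $V$. The order of $\Omega\wedge\dlog\tau$ along it equals $\ord_w\Omega$, and it is at least $-1$ by log canonicity.
\end{proof}

\begin{definition}
A \emph{boundary valuation} is a logarithmic divisorial valuation of $K$ along which $\Omega$ has a simple pole.
\end{definition}

The prime factors of $p$ give boundary valuations, and so does $\val_e$ for $e$ close to the order.

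\section{Compactifications}\label{sec:models}

\subsection{Reminders on varieties of Fano type}
A normal projective variety $Y$ is of \emph{Fano type} if there is a klt pair $(Y,\Delta)$ with $-(K_Y+\Delta)$ ample. It is equivalent to ask for $-(K_Y+\Delta)$ to be nef and big. We need three facts.
\begin{itemize}
\item[(F1)] Let $(Y,\Delta)$ be klt. Any finite set of exceptional divisors over $Y$ with log discrepancy at most one is the set of exceptional divisors of a projective birational morphism $Y'\to Y$ with $Y'$ $\Q$-factorial \cite[Corollary~1.4.3]{BCHM}.
\item[(F2)] A $\Q$-factorial variety of Fano type is a Mori dream space \cite[Corollary~1.3.2]{BCHM}. So its effective cone is rational polyhedral, each rational class in this cone has an effective multiple, and nef divisors are semiample. For any divisor there is a minimal model program that terminates \cite[Proposition~1.11]{HuK}.
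\item[(F3)] The birational steps of such a program preserve $\Q$-factoriality and Fano type \cite[Lemma~2.8]{PS}.
\end{itemize}

\subsection{Models}
Let $A'=A[q^{-1}]$, where $q\in A$ is a nonzero multiple of $p$. This ring is factorial, and $\Omega$ has neither zeros nor poles on $\Spec A'$. We identify prime divisors with their valuations.

\begin{definition}
A \emph{model} of $A'$ is a $\Q$-factorial variety $Y$ of Fano type, with function field $K$, whose prime divisors are exactly those of $\Spec A'$ together with a finite set $\Sigma$ of boundary valuations. We call $\Sigma$ the \emph{boundary} of the model and write $D_w$ for the divisor of $w\in\Sigma$.
\end{definition}

On a model, $\dv\Omega=-D_\Sigma$ with $D_\Sigma=\sum_{w\in\Sigma}D_w$. The pair $(Y,D_\Sigma)$ is log canonical by Proposition~\ref{prop:lc}(1). For integers $c_w$ we have
\begin{equation}\label{eq:sections}
H^0\Big(Y,-\sum_{w\in\Sigma}c_wD_w\Big)=\{g\in A':w(g)\geq c_w\text{ for all }w\in\Sigma\}.
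\end{equation}

\begin{lemma}\label{lem:first}
The ring $A[p^{-1}]$ has a model.
\end{lemma}

\begin{proof}
Let $Y=\Proj R_e$. It is the union of $X$ and one prime divisor $\Proj\C[S]$, which is $\Q$-Cartier and ample and has valuation $\val_e$. Since $A$ is factorial, this divisor generates the class group. So $Y$ is $\Q$-factorial and every nonzero effective divisor is ample. Let $\Sigma$ consist of $\val_e$ and the prime factors of $p$. The pair $(Y,D_\Sigma)$ is log canonical, and it is klt away from $D_\Sigma$. Hence $(Y,\frac12D_\Sigma)$ is klt, and $-(K_Y+\frac12D_\Sigma)\sim_\Q\frac12D_\Sigma$ is ample.
\end{proof}

\begin{lemma}\label{lem:enlarge}
If $A'$ has a model with boundary $\Sigma$, then it has a model with boundary $\Sigma'$ for every finite set $\Sigma'\supseteq\Sigma$ of boundary valuations.
\end{lemma}

\begin{proof}
Let $(Y,\Delta)$ be klt with $-(K_Y+\Delta)$ ample. For $0<\epsilon<1$ the same is true of $\Delta_\epsilon=(1-\epsilon)D_\Sigma+\epsilon\Delta$. The elements of $\Sigma'\setminus\Sigma$ are exceptional over $Y$ and have log discrepancy zero for $(Y,D_\Sigma)$. So for small $\epsilon$ they have log discrepancy less than one for $(Y,\Delta_\epsilon)$. Extract them by (F1). The crepant pull-back of $(Y,\Delta_\epsilon)$ is a klt pair whose anti-log-canonical divisor is nef and big.
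\end{proof}

\subsection{Removing a divisor}
Inverting an arbitrary function destroys the log Calabi--Yau property. The next proposition replaces a given function by one that can be inverted, without losing any vanishing along the boundary.

\begin{proposition}\label{prop:rigid}
Suppose that $A'$ has a model $Y$ with boundary $\Sigma$, and let $f\in A'\setminus0$. Then there are $k\geq1$ and $h\in A'\setminus0$ such that $w(h)\geq k\,w(f)$ for all $w\in\Sigma$ and $A'[h^{-1}]$ has a model.
\end{proposition}

\begin{proof}
Put
\[
L_k(f,\Sigma)=\{g\in A':w(g)\geq k\,w(f)\text{ for all }w\in\Sigma\}.
\]
The ratios of two elements of the same $L_k(f,\Sigma)$, for varying $k$, form a subfield $K(f,\Sigma)$ of $K$. We argue by induction on its transcendence degree.

Suppose first that $K(f,\Sigma)=\C$. Consider the effective divisor
\[
F=\dv_Y(f)-\sum_{w\in\Sigma}w(f)D_w ,
\]
whose components are the prime factors of $f$ in $A'$. By \eqref{eq:sections} we have $h^0(Y,kF)=1$ for all $k\geq1$. Run an $F$-minimal model program $Y\dashrightarrow Y'$. Since $F$ is effective, every step is birational and only components of $F$ are contracted. The image $F'$ of $F$ is effective and semiample, and $h^0(Y',kF')=1$ for all sufficiently divisible $k$. Hence $F'=0$. So the contracted divisors are exactly the components of $F$, and $Y'$ is a model of $A'[f^{-1}]$. We take $h=f$.

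Now suppose that $K(f,\Sigma)$ contains a nonconstant $\varphi$. Subtracting a constant if necessary, we may assume $\nu(\varphi)\neq0$. Then for $e$ close to the order, the boundary valuation $w_0=\val_e$ has $w_0(\varphi)\neq0$. Take a model with boundary $\Sigma'=\Sigma\cup\{w_0\}$, and on it consider the divisors
\[
G_s=-sD_{w_0}-\sum_{w\in\Sigma'\setminus\{w_0\}}w(f)D_w\qquad(s\in\R).
\]
The class of $G_s$ is effective for $s=w_0(f)$ and is not effective for $s\gg0$. By (F2) there is a largest $s_0$ for which it lies in the effective cone. This $s_0$ is rational, and some multiple $kG_{s_0}$ has a nonzero section $f'$.

Since $s_0\geq w_0(f)$, we have $L_l(f',\Sigma')\subseteq L_{kl}(f,\Sigma)$ for all $l$. A nonzero $g\in L_l(f',\Sigma')$ satisfies $w_0(g)\geq kls_0$, and the maximality of $s_0$ forces equality. So $w_0$ is trivial on the subfield $K(f',\Sigma')$ of $K(f,\Sigma)$, but it is not trivial on $K(f,\Sigma)$. This extension is therefore not algebraic. The induction hypothesis applies to $(f',\Sigma')$, and the function it provides also works for $(f,\Sigma)$.
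\end{proof}

\section{The cluster structure}\label{sec:cluster}

\subsection{Units and gradings}
For $A'$ as above, let $\Lambda(A')=\nu(A'^\times)\subseteq M$.

\begin{proposition}\label{prop:grading}
Suppose that $A'$ has a model. Then the following hold.
\begin{enumerate}
\item For units $u,u'$ and $t\in\ft$ we have $\{u,u'\}=\lambda(\nu(u),\nu(u'))uu'$ and $tu=\bar t(\nu(u))u$.
\item There are a saturated sublattice $M_0\subseteq M$ and a grading of $A'$ by $M/M_0$ in which each nonzero homogeneous $f$ has degree $\nu(f)+M_0$. The lattice $N_0=M_0^\perp\subseteq N$ has rank at least $\rk\Lambda(A')$.
\item If $w$ is a logarithmic valuation and $f'$ is a homogeneous component of $f$, then $w(f')\geq w(f)$.
\item For primitive $\eta\in N_0$, let $w_\eta(f)$ be the least value of $\eta$ on the degrees occurring in $f$. Then $w_\eta$ is a boundary valuation.
\end{enumerate}
\end{proposition}

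\begin{proof}
Let $Y$ be a model with boundary $\Sigma$. The elements $\{u,u'\}/uu'$ and $tu/u$ lie in $A'$ and have nonnegative value at every $w\in\Sigma$. So they are regular on $Y$, hence constant. By \eqref{eq:symbol} this proves (1).

Let $\fa$ be the span of $\ft$ and of the $\xi_u$ with $u\in A'^\times$. It consists of Poisson derivations of $A'$. The commutators $[\xi_u,\xi_{u'}]$ and $[t,\xi_u]$ are the Hamiltonian derivations of the constants in (1), so $\fa$ is abelian. The valuations in $\Sigma$ are logarithmic, so $\fa$ preserves the finite dimensional spaces \eqref{eq:sections}. These exhaust $A'$. Therefore $A'$ is the direct sum of its generalized eigenspaces $A'_\chi$ for $\chi\in\fa^*$. Both the product and the bracket map $A'_\chi\times A'_{\chi'}$ to $A'_{\chi+\chi'}$.

If $f\in A'_\chi$ is nonzero, then \eqref{eq:symbol} gives $\chi(\xi)=\bar\xi(\nu(f))$ for all $\xi\in\fa$. So we obtain the grading in (2) by taking for $M_0$ the common kernel in $M$ of these $\bar\xi$. The space $(N_0)_\C$ contains $\lambda(\Lambda(A')_\C,\cdot)+\bar\ft$. Since $\lambda(M_\C,\cdot)+\bar\ft=N_\C$, this subspace has codimension at most $n-\rk\Lambda(A')$. This proves (2). Part (3) holds because $\fa$ preserves the subspace $\{g\in A':w(g)\geq w(f)\}$.

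For (4), the valuation $w_\eta$ is logarithmic because the bracket and $\ft$ respect the grading. Consider the $\C^*$-action defined by $\eta$. We have $K=K_0(s)$, where $K_0$ is the field of invariants and $s$ has weight one. The valuations $w_{\pm\eta}$ are the orders at $s=0$ and $s=\infty$, so they are divisorial. Write $\Omega=c\,\dlog s\wedge\Omega_0$, with $\Omega_0$ a top form of $K_0$. The divisor of $c$ on $\Spec A'$ is invariant. As $A'$ is factorial and its units are homogeneous, $c=c_0s^j$ with $c_0\in K_0$ and $j\in\Z$. The orders of $\Omega$ along $w_{\pm\eta}$ are then $\pm j-1$. Proposition~\ref{prop:lc}(1) gives $j=0$.
\end{proof}

\subsection{The open torus}

\begin{proposition}\label{prop:step}
Suppose that $A'$ has a model and $\rk\Lambda(A')<n$. Then there is $h\in A'\setminus0$ such that $A'[h^{-1}]$ has a model and $\nu(h)\notin\Lambda(A')_\Q$.
\end{proposition}

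\begin{proof}
Write $A'=A[q^{-1}]$ and $\Lambda=\Lambda(A')$, and let $N_0$ be as in Proposition~\ref{prop:grading}. Choose $e$ close to the order so that the last assertion of Lemma~\ref{lem:e} holds for $p$ and $q$. If $N_0\neq N$, we also take $e\notin N_0$. Writing elements of $A'$ as $a/q^j$, we see from the definition of $\val_e$ that
\begin{equation}\label{eq:ineq}
\pair{\nu(g)}e\geq\val_e(g)\qquad(g\in A'\setminus0).
\end{equation}

We claim that the nonzero space $\Lambda^\perp\subseteq N_\R$ contains a nonzero vector of the form
\[
\ell=\epsilon e+\eta,\qquad \epsilon\in\{0,1\},\quad\eta\in(N_0)_\R .
\]
If $(N_0)_\R\cap\Lambda^\perp\neq0$, this holds with $\epsilon=0$. Otherwise the inequality $\rk N_0\geq\rk\Lambda$ gives $N_\R=(N_0)_\R\oplus\Lambda^\perp$. Then $N_0\neq N$, and we take for $\ell$ the projection of $e$ to $\Lambda^\perp$.

Choose $m\in M$ with $\pair m\ell>0$. By Proposition~\ref{prop:lc}(3) we can write $m=m'-j\nu(p)$ with $m'\in S$. The element $a_{m'}p^{-j}$ of $A'$ has value $m$ under $\nu$ and value $\pair me$ under $\val_e$. Its homogeneous components have distinct values under $\nu$, so one of them, say $f$, has $\nu(f)=m$. By Proposition~\ref{prop:grading}(3) we have $\val_e(f)\geq\pair me$.

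By Lemma~\ref{lem:enlarge} there is a model whose boundary contains $\val_e$ and the $w_{\pm\eta_i}$ for a basis $(\eta_i)$ of $N_0$. Let $h$ and $k$ be given by Proposition~\ref{prop:rigid} for this model and for $f$. The inequalities at the $w_{\pm\eta_i}$ say that $h$ is homogeneous of the same degree as $f^k$. So $\pair{\nu(h)}\eta=k\pair m\eta$. The inequality at $\val_e$, together with \eqref{eq:ineq}, gives
\[
\pair{\nu(h)}e\geq\val_e(h)\geq k\val_e(f)\geq k\pair me .
\]
Hence $\pair{\nu(h)}\ell\geq k\pair m\ell>0$. Since $\ell$ vanishes on $\Lambda$, we conclude that $\nu(h)\notin\Lambda_\Q$.
\end{proof}

\begin{theorem}\label{thm:torus}
There are prime elements $x_1,\dots,x_n$ of $A$, including the prime factors of $p$, such that
\[
A[(x_1\cdots x_n)^{-1}]=\C[x_1^{\pm1},\dots,x_n^{\pm1}].
\]
The values $\varepsilon_i=\nu(x_i)$ form a basis of $M$. Moreover $\{x_i,x_j\}=\lambda(\varepsilon_i,\varepsilon_j)x_ix_j$, each $x_i$ is a $T$-eigenvector, and $\Omega$ is a constant multiple of $\dlog x_1\wedge\dots\wedge\dlog x_n$.
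\end{theorem}

\begin{proof}
Start with Lemma~\ref{lem:first} and apply Proposition~\ref{prop:step} at most $n$ times. We reach a ring $A'=A[q^{-1}]$ which has a model and satisfies $\rk\Lambda(A')=n$. Then $M_0=0$ in Proposition~\ref{prop:grading}. So $A'=\bigoplus_{m\in M}A'_m$, and all nonzero elements of $A'_m$ have value $m$. Since the residue field of $\nu$ is $\C$, each $A'_m$ has dimension at most one. By Proposition~\ref{prop:lc}(3) none of them is zero. Thus $A'$ is a Laurent polynomial ring, and $\nu$ identifies $A'^\times/\C^*$ with $M$.

As $A^\times=\C^*$, the distinct prime factors of $q$ form a basis of $A'^\times/\C^*$. These are the $x_i$. The assertions on the bracket and on $T$ follow from Proposition~\ref{prop:grading}(1). Finally $\sigma(\dlog x_1,\dots,\dlog x_n)$ is constant, since $\pi$ and the $t_i$ have constant coefficients in these logarithmic coordinates.
\end{proof}

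\subsection{The seed}\label{sec:seed}
We identify $M$ with $\Z^n$ using the basis $(\varepsilon_i)$, and write $T_0$ for the torus of Theorem~\ref{thm:torus}. Let $E_i=\{x_i=0\}\subset X$. Call $i$ \emph{frozen} if $x_i$ divides $p$, and \emph{mutable} otherwise.

By \eqref{eq:res}, the index $i$ is frozen exactly when the $x_j$ with $j\neq i$ are algebraically independent on $E_i$. In this case $\ord_{E_i}$ is the order in $x_i$ of the Laurent expansion. For a mutable index, the relation among the remaining variables turns out to be an exchange binomial.

\begin{lemma}\label{lem:binomial}
Let $k$ be mutable, and let $M_k$ be the span of the $\varepsilon_j$ with $j\neq k$. There are a primitive $b_k\in M_k$ and constants $c_k,d_k\in\C^*$ such that $x^{b_k}+c_k$ vanishes on $E_k$ and
\begin{equation}\label{eq:compat}
\lambda(\varepsilon_j,b_k)=\delta_{jk}d_k\quad\text{for all }j,\qquad \bar t(b_k)=0\quad\text{for all }t\in\ft .
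\end{equation}
\end{lemma}

\begin{proof}
Let $J\subset\C[M_k]$ be the ideal of Laurent polynomials vanishing on $E_k$. It is a nonzero prime ideal. The derivations $\xi_{x_j}$ with $j\neq k$ and $t\in\ft$ preserve the ring $A[x_j^{-1}:j\neq k]$ and multiply $x_k$ by constants. So they preserve $J$. They act diagonally on monomials. Hence $J$ is generated by $J\cap\C[L]$, where
\[
L=\{m\in M_k:\lambda(\varepsilon_j,m)=0\text{ for }j\neq k,\ \ \bar t(m)=0\text{ for }t\in\ft\}.
\]
By \eqref{eq:nondeg} the functional $\lambda(\varepsilon_k,\cdot)$ is injective on $L_\C$. So the saturated lattice $L$ has rank at most one. It is nonzero because $J$ is. Let $b_k$ generate $L$. The nonzero prime ideal $J\cap\C[x^{\pm b_k}]$ is generated by some $x^{b_k}+c_k$.
\end{proof}

By \eqref{eq:compat} the vectors $b_k=(b_{jk})_j$ are linearly independent, and for mutable $j$ and $k$ we have
\[
d_jb_{jk}=\lambda(b_k,b_j)=-d_kb_{kj}.
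\]
Join $j$ and $k$ by an edge when $b_{jk}\neq0$. On each connected component of this graph the ratios $d_j/d_k$ are rational. Replacing $b_k$ by $-b_k$ changes the sign of $d_k$, so we may arrange that these ratios are positive. Then $\widetilde B=(b_{jk})$ is a skew-symmetrizable exchange matrix of full rank. Since the $b_k$ are independent, we may also rescale the $x_i$ so that all $c_k$ equal $1$. This is our seed.

\begin{lemma}\label{lem:mutation}
Let $k$ be mutable and $y=x^{b_k}$. The valuation $\ord_{E_k}$ is that of the divisor $\{y=-1\}$ in the mutated torus $T_k$.
\end{lemma}

\begin{proof}
Complete $y$ to a basis $y,y_3,\dots,y_n$ of the monomials with exponent in $M_k$. Write $1+y=gx_k^a$, where $a\geq1$ and $\ord_{E_k}(g)=0$. Up to a constant,
\[
\Omega=\frac{1+y}{y}\;\dlog x_k\wedge\dlog g\wedge\dlog y_3\wedge\dots\wedge\dlog y_n .
\]
The left hand side has order zero along $E_k$. By \eqref{eq:res} we must have $a=1$, and $g,y_3,\dots,y_n$ must be algebraically independent on $E_k$. Now $g=(1+y)/x_k$ is $x_k'$ times a monomial with exponent in $M_k$. So $g,y,y_3,\dots,y_n$ are coordinates on $T_k$. They are units along $E_k$, and the center of $\ord_{E_k}$ on $T_k$ is a subvariety of $\{y=-1\}$ of dimension $n-1$. The lemma follows.
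\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The tori $T_0$ and $T_k$ agree away from $\{x^{b_k}=-1\}$. By Lemma~\ref{lem:mutation}, the prime divisors of $T_0$ and of the $T_k$, taken together, are exactly those of $\Spec A[p^{-1}]$. By normality and \eqref{eq:bound} we get $A[p^{-1}]=\mathcal U$. The subring $A$ is cut out by the conditions $\ord_{E_i}\geq0$ for frozen $i$, and these valuations are the orders in the frozen variables. This proves (1).

Part (2) follows from \eqref{eq:compat} and \S\ref{sec:rem}; the equalities $\bar t(b_k)=0$ make all exchange relations $T$-homogeneous. Part (3) holds because distinct monomials in the $x_i$ have distinct values.

For (4), take $e$ so that the last assertion of Lemma~\ref{lem:e} holds for all $x_i$. Then
\[
x^{b_k}=\tilde x^{b_k}\tau^{\pair{b_k}e}.
\]
Consider the seed $(\tilde x_1,\dots,\tilde x_n,\tau)$ in which $\tau$ is frozen and $\widetilde B$ has the extra row $(\pair{b_k}e)_k$. Its exchange relations are
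\[
\tilde x_k\,\tilde x_k'=\tau^{[\pair{b_k}e]_+}\tilde x^{[b_k]_+}+\tau^{[-\pair{b_k}e]_+}\tilde x^{[-b_k]_+},
\]
which are the $\mathcal A$-mutations with coefficients of \cite[\S3.2]{BFMN}. Its initial and adjacent tori are $T_0\times\C^*$ and the $T_k\times\C^*$. So, with frozen variables inverted, its upper cluster algebra is $A[p^{-1},\tau^{\pm1}]$. Inside this ring, $R_e$ is cut out by regularity along the divisors $E_i\times\C^*$ for frozen $i$, and along the central fiber. The former give the orders in the frozen $\tilde x_i$. The latter gives the order in $\tau$, because the $\tilde x_i$ restrict to independent monomials on the central fiber. Hence $R_e$ is the upper cluster algebra of this seed.
\end{proof}

\section{Examples and applications}\label{sec:ex}

To apply Theorem~\ref{main} one computes leading terms and solves a linear system. We illustrate this in two settings.

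\subsection{Polynomial rings}

\begin{corollary}\label{cor:poly}
Let $T$ act diagonally on $A=\C[u_1,\dots,u_n]$, preserving a Poisson bracket. Suppose that for some monomial order
\[
\{u_i,u_j\}=\lambda_{ij}u_iu_j+(\text{monomials smaller than }u_iu_j),
\]
and that no nonzero vector in the kernel of $(\lambda_{ij})$ has $\ft$-weight zero. Then $A$ is an upper cluster algebra, compatibly with the bracket and with $T$.
\end{corollary}

\begin{proof}
Only finitely many comparisons of monomials are involved, so we may assume that the order refines a grading with positive weights. Then minus the leading exponent is a nondegenerate Poisson toric degeneration.
\end{proof}

\begin{example}
Suppose that for each $k$ there is $h_k\in\ft$ such that $h_k(u_k)\neq0$ and
\[
\{u_k,u_j\}-h_k(u_j)u_k\in\C[u_1,\dots,u_{k-1}]\qquad(j<k).
\]
This holds for the Poisson CGL extensions of \cite{GY}, symmetric or not. Use the lexicographic order with $u_n>\dots>u_1$. The functional $\lambda(\nu(u_k),\cdot)-\bar h_k$ vanishes on $\nu(u_j)$ for $j<k$, but not on $\nu(u_k)$. So these functionals span $N_\C$, and the corollary applies.
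\end{example}

\subsection{Belavin--Drinfeld brackets}
Let $G$ be a simply connected simple group with maximal torus $H$ and opposite Borel subgroups $B_\pm$. We identify $\mathfrak g$ with its dual by an invariant form and normalize root vectors by $(e_\alpha,e_{-\alpha})=1$. A \emph{Belavin--Drinfeld triple} is an isometry $\gamma\colon\Gamma_1\to\Gamma_2$ between sets of simple roots which has no periodic point. Its $r$-matrices \cite{BD} are
\[
r=r_0+\sum_{\alpha>0}e_{-\alpha}\otimes e_\alpha+\sum_{\alpha>0,\ j\geq1}e_{-\alpha}\wedge e_{\gamma^j\alpha}.
\]
The last sum runs over the pairs for which $\gamma^j\alpha$ is defined, with suitably scaled root vectors. The tensor $r_0+r_0^{21}$ is the Cartan part of the Casimir element, and
\begin{equation}\label{eq:r0}
(\gamma\alpha\otimes1)r_0+(1\otimes\alpha)r_0=0\qquad(\alpha\in\Gamma_1).
\end{equation}
Two such matrices $r,r'$, for triples $\gamma,\gamma'$, define a Poisson bivector $\pi=r^R-r'^L$ on $G$. It is invariant under $T=H_\gamma\times H_{\gamma'}$, acting on the left and on the right. Here $H_\gamma\subseteq H$ is the largest subtorus on which $\alpha=\gamma\alpha$ for all $\alpha\in\Gamma_1$.

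Let $w_\circ$ be the longest element of the Weyl group and put $\iota=-w_\circ$. The pair is \emph{aperiodic} if the partial bijection $\gamma'^{-1}\iota\gamma\iota$ of the simple roots has no periodic point. Gekhtman, Shapiro and Vainshtein conjectured that Belavin--Drinfeld brackets have compatible cluster structures \cite{GSV12}, and they constructed them for aperiodic pairs in type $A$ \cite{GSV23}. Aperiodicity is what gives \eqref{eq:nondeg} in the following proof.

\begin{corollary}
For an aperiodic pair, $\mathcal O(G)$ is an upper cluster algebra compatible with $\pi$.
\end{corollary}

\begin{proof}
The ring $\mathcal O(G)$ is factorial. Write $\pi=\pi_0+\pi_1$, where $\pi_1$ comes from the last sums in $r$ and $r'$. Fix a reduced word $(i_1,\dots,i_l)$ for $w_\circ$. The root subgroups $x_{\pm i}$ give birational coordinates
\[
g=x_{-i_1}(s_1)\cdots x_{-i_l}(s_l)\;h\;x_{i_l}(s'_l)\cdots x_{i_1}(s'_1),\qquad h\in H .
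\]
They are log-canonical for the standard bracket, and the open double Bruhat cell is a single $H$-orbit of its symplectic leaves \cite{FZ,KZ}. These coordinates are $H\times H$-eigenvectors, so they are log-canonical for $\pi_0$ as well.

\emph{The degeneration.} Each term of $\pi_1$ shifts either the left or the right weight by $\gamma^j\alpha-\alpha$ or $\gamma'^j\alpha-\alpha$, with a sign depending only on the side. Since $\gamma$ and $\gamma'$ have no periodic points, there is a linear function $\psi$ of the $H\times H$-weight which is negative on all these shifts. Order the monomials $h^\mu s^as'^{a'}$ first by $\pair\mu{\rho^\vee}$, then by $\psi$, and then lexicographically in $(\mu,a,a')$. Let $\nu$ be minus the largest exponent.

For a matrix coefficient $\pair{v^*}{gv}$ of the irreducible module $V_\mu$, the part of top degree in $h$ is
\[
h^\mu\,\pair{v^*}{x_{-i_1}(s_1)\cdots x_{-i_l}(s_l)v_\mu}\,\pair{v_\mu^*}{x_{i_l}(s'_l)\cdots x_{i_1}(s'_1)v}.
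\]
The lexicographic leading exponents of either factor are the lattice points of the string polytope of $\mu$ \cite{Kav}. Inserting $\psi$ in the order does not change the leading exponent of a weight vector. By the Peter--Weyl theorem and \cite{Lit}, $S$ is the set of lattice points of a rational polyhedral cone, as in \cite{AB}. Condition (2) of Definition~\ref{def:main} holds because only finitely many dominant $\mu$ have bounded $\pair\mu{\rho^\vee}$.

Invariant vector fields preserve the Peter--Weyl summands, and $\pi_1$ lowers $\psi$. So $\nu(\pi_1(df,df'))>\nu(f)+\nu(f')$ for weight vectors, and hence for all nonzero $f,f'\in\mathcal O(G)$. Thus $\nu$ is a Poisson toric degeneration, and $\lambda$ is the matrix of $\pi_0$.

\emph{Nondegeneracy.} Let $m\in M_\C$ lie in the space \eqref{eq:nondeg}. The corresponding multivalued monomial $f$ is a Casimir function of $\pi_0$. Let $(\mu,\mu')$ be its $H\times H$-weight. Let $\zeta,\zeta'\in\mathfrak g$ be the right and left translates of $\dlog f$ at a general point $g$. Then $\zeta=\Ad_g\zeta'$, and their Cartan components are $\mu$ and $\mu'$. Write $\zeta_+$ for the $\mathfrak n_+$-component and $r_0(\mu)=(\mu\otimes1)r_0$. The Casimir condition reads
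\[
r_0(\mu)+\zeta_+=\Ad_g\big(r'_0(\mu')+\zeta'_+\big).
\]
This relates two elements of $\mathfrak b_+$. Subtracting $\zeta=\Ad_g\zeta'$ gives a relation between two elements of $\mathfrak b_-$. As $g$ lies in both $B_+w_\circ B_+$ and $B_-w_\circ B_-$, in each relation the Cartan components correspond under $w_\circ$. So
\[
r_0(\mu)=w_\circ r_0'(\mu'),\qquad\mu=w_\circ\mu' .
\]
Since $f$ has $T$-weight zero, $\mu=\gamma a-a$ and $\mu'=\gamma'a'-a'$, with $a$ and $a'$ in the spans of $\Gamma_1$ and $\Gamma_1'$. By \eqref{eq:r0} we have $r_0(\mu)=-a$ and $r_0'(\mu')=-a'$. Hence $a=w_\circ a'$ and $\gamma\iota a'=\iota\gamma'a'$. So $\gamma'^{-1}\iota\gamma\iota$ permutes the support of $a'$, and aperiodicity gives $a'=a=0$. Thus $f$ is an $H\times H$-invariant Casimir function of the standard bracket. It is therefore constant, and $m=0$. Theorem~\ref{main} now applies.
\end{proof}

\end{document}
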